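# The Bass–Quillen conjecture for torsors over regular rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a regular ring and let $G$ be a totally isotropic reductive $R$-group scheme. We prove that every Zariski locally trivial $G$-torsor over $\mathbb A^d_R$ is extended from $R$. No condition is imposed on the dimension, the ramification, the residue characteristics, or the type of $G$. The proof studies the space of lifts of a torsor to a polynomial resolution of $R$. Bruhat–Tits buildings provide a lift in the cdh topology. A descent theorem for space-valued functors, proved without resolution of singularities, then provides a lift over $R$.

# Part I. The lifting criterion

## 1. Introduction

The Bass–Quillen conjecture predicts that vector bundles on affine space over a regular ring come from the base. Its extension to torsors under reductive groups is formulated in [Čes22, §3.6]. For vector bundles, the theorems of Quillen, Suslin, Lindel and Popescu cover bases of dimension at most two and unramified bases; see [Čes22, §2.1]. Rao treated dimension three in residue characteristics other than $2$ and $3$ [Rao88]. Li removed that restriction by proving Quillen's local parameter conjecture in dimension four [Li26].

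For general groups, Česnavičius proved the conjecture over regular rings containing a field [Čes24, Theorem 1.5], extending earlier cases such as those of [AHW18]. Guo and Liu treated groups defined over a valuation ring [GL25], and Liu settled the unramified case [Liu26]. These results rest on presenting the base as a limit of smooth algebras, and a ramified regular local ring has no such presentation. We prove the conjecture for every regular base.

A reductive $R$-group is *totally isotropic* if, over each local ring of $R$, it has a parabolic subgroup that is proper in every simple factor of every geometric fibre. Split and quasi-split groups are examples. The conjecture is false without this hypothesis, already over fields.

**Theorem 1.1 (Bass–Quillen for torsors).** *Let $R$ be a regular ring and $G$ a totally isotropic reductive $R$-group. Every Zariski locally trivial $G$-torsor over $\mathbb A^d_R$ is extended from $R$.*

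*More generally, let $E$ be a $G$-torsor over $\mathbb A^d_R$ whose restriction to the zero section is Zariski locally trivial. If $E$ is generically trivial, or if $R$ is flat over $\mathbb Z$, then $E$ is extended from $R$.*

The case $G=\mathrm{GL}_n$ is the original conjecture. Consequences for quadratic spaces and Azumaya algebras are given in Corollary 9.1. The proof uses Liu's preprint for smooth $\mathbb Z$-algebras. It does not settle Quillen's parameter conjecture in dimension five or more, which is stronger than the vector bundle case.

### 1.1. A descent theorem

The ramified case is reached through a statement that does not involve torsors.

**Definition 1.2.** A functor $\Theta$ from algebras over a fixed ring to spaces is *excisive* if it has the following properties.

- **(E1)** It commutes with filtered colimits.
- **(E2)** It is a Zariski sheaf. It therefore extends to quasi-compact quasi-separated schemes.
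- **(E3)** If $(a,b)$ is a regular sequence in $O$, with $Z=O/(a,b)$ and blow-up $X=\{aY_1=bY_0\}\subset\mathbb P^1_O$, then
$$\Theta(O)\simeq\Theta(X)\times_{\Theta(\mathbb P^1_Z)}\Theta(Z).$$
- **(E4)** If $f\in O$ is a nonzerodivisor and $I$ is an ideal with $fI=I$, then
$$\Theta(O)\simeq\Theta(O[1/f])\times_{\Theta((O/I)[1/f])}\Theta(O/I).$$

It is *acyclic* if its value on every valuation ring, including every field, is contractible.

**Theorem 1.3 (Descent on regular rings).** *Let $R$ be a regular ring of finite Krull dimension. If $\Theta$ is an acyclic excisive functor on $R$-algebras, then $\Theta(R)$ is contractible.*

### 1.2. Outline of the proof

**The criterion.** Section 2 attaches to a torsor $E$ a functor $\Lambda_E$ of lifts. A point of $\Lambda_E(R)$ forces $E$ to be trivial. By Theorem 1.3, a cdh-local point suffices once $\Lambda_E$ is known to be an excisive Nisnevich sheaf.

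**Descent.** Part II proves Theorem 1.3 by eliminating one regular parameter at a time. We follow the obstruction through a sequence of blow-ups. Such a sequence can fail to converge to a valuation ring, and we repair this by passing to ultrapowers.

**Lifts.** Part III verifies excision and constructs the cdh-local point from parahoric structures at infinity. Part IV assembles the proof.

| Result | Main tools | Location |
|---|---|---|
| Descent on regular rings | Polydiscs and ultrapowers | Sections 3–6 |
| Excision for $\Lambda_E$ | The smooth case and formal gluing | Theorem 7.2 |
| A cdh-local lift | Affine flag varieties and buildings | Theorem 8.1 |

Several ideas come from earlier work. Deriving matrix groups by free resolutions goes back to Gersten [Ger71], and the homotopy $t\mapsto st$ is Quillen's [Qui76]. Comparing an extension from smooth algebras with its cdh sheafification is a method of Elmanto and Morrow [EM23]. Section 5 adapts Abhyankar's argument on quadratic transforms [Abh56]. Section 6 uses pseudo-limits in the sense of Kaplansky [Kap42]. Soulé studied $G(k[t])$ through the building at infinity [Sou79].

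### 1.3. Notation and conventions

Rings are commutative, and regular rings are Noetherian. Limits and fibres of spaces are homotopy limits and fibres. A regular sequence may generate the unit ideal. A *resolution* of a ring is a weak equivalence onto it from a simplicial ring. Polynomial algebras may have infinitely many variables.

Geometric realization is written $|\cdot|$. It preserves fibre sequences whose base is connected in each degree, and cartesian squares whose final corner is connected in each degree.

## 2. A criterion for triviality

Fix a smooth $\mathbb Z$-algebra $B$ and a totally isotropic, simply connected semisimple $B$-group $G$. For a $B$-algebra $O$, let $\Phi(O)$ be the groupoid of $G$-torsors over $O[t]$ with a trivialization along $t=0$. The trivial object has automorphism group
$$H(O)=\ker\bigl(G(O[t])\to G(O)\bigr).$$

We use two known results.

- **(F)** Consider a torsor over $\mathbb A^1_\kappa$ under a reductive group over a field $\kappa$, trivial at $t=0$. It is trivial if and only if it is generically trivial, and if and only if it extends to $\mathbb P^1_\kappa$. These conditions always hold in characteristic zero. See [RR84], [Gil02] and [Čes22, §3.5].
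- **(L)** Let $A$ be a smooth $\mathbb Z$-algebra and let the group be totally isotropic over $A$. A generically trivial torsor over $A[t]$ is Zariski locally trivial [CF23], and such a torsor is extended from $A$ [Liu26].

Together they show that
$$\Phi(A)\simeq \mathrm BH(A)\quad\text{for every filtered colimit $A$ of smooth $B$-algebras.}\tag{2.1}$$

**Definition 2.1.** Choose a resolution $O_\bullet\to O$ by polynomial $B$-algebras and put $L\Phi(O)=|\Phi(O_\bullet)|$. For a $B$-algebra $R$ and $E\in\Phi(R)$, define a functor on $R$-algebras by
$$\Lambda_E(O)=\operatorname{fib}_{E_O}\bigl(L\Phi(O)\to\Phi(O)\bigr).$$

Thus $L\Phi$ is the nonabelian left derived functor of $\Phi$. It commutes with filtered colimits, and $L\Phi(O)=|L\Phi(A_\bullet)|$ for every resolution $A_\bullet$ of $O$. By (2.1), $L\Phi(O)$ is connected. Hence
$$\Lambda_E(R)\ne\varnothing\quad\Longrightarrow\quad E\text{ is trivial}.\tag{2.2}$$

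For a functor $\Lambda$ on $R$-algebras, let $\Lambda^{\rm cdh}$ be its cdh sheafification on finitely presented $R$-schemes, extended by filtered colimits.

**Theorem 2.2 (The lifting criterion).** *Let $R$ be a regular local ring and $\Lambda$ an excisive Nisnevich sheaf on $R$-algebras. Then $\Lambda(R)\to\Lambda^{\rm cdh}(R)$ is an equivalence.*

*Proof, assuming Theorem 1.3.* The points of the cdh site are the henselian valuation rings [EHIK21, §2.1], so $\Lambda$ and $\Lambda^{\rm cdh}$ agree on them. The functor $\Lambda^{\rm cdh}$ satisfies (E1)–(E3) by construction.

Let $\mathfrak p$ be a prime of a henselian valuation ring $V$. Apply (E4) for $\Lambda$ with $I=\mathfrak p$ and take the colimit over $f\notin\mathfrak p$. This shows that $\Lambda$, hence $\Lambda^{\rm cdh}$, is cartesian on the square $V,\ V_{\mathfrak p},\ V/\mathfrak p,\ \kappa(\mathfrak p)$. By [EHIK21, Theorem A], a cdh sheaf with (E1) and this property, over a base of finite valuative dimension, is cartesian on all Milnor squares. This gives (E4) for $\Lambda^{\rm cdh}$.

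Let $\Theta$ be the fibre of $\Lambda\to\Lambda^{\rm cdh}$ over a point of $\Lambda^{\rm cdh}(R)$. It is an excisive Nisnevich sheaf, contractible on henselian valuation rings. Nisnevich sheaves are hypercomplete in finite Krull dimension [CM21, §3], so $\Theta$ is contractible on valuation rings of finite rank. Every valuation ring over $R$ is a filtered colimit of these. Thus $\Theta$ is acyclic, and Theorem 1.3 applies. ∎

# Part II. Descent on regular rings

## 3. Supports

In this part $\Theta$ is always acyclic and excisive. It is *supported on* an element $g$ if it is contractible on every algebra in which $g$ is invertible. An algebra or scheme is *bad* if its value under $\Theta$ is empty. A filtered colimit of bad algebras is bad, and an algebra mapping to a bad algebra is bad.

**Lemma 3.1 (Three reductions).**

(a) *Fix elements of a ring $O$. If $\Theta(O)\neq\varnothing$ for every $\Theta$ on $O$-algebras supported on these elements, then every such $\Theta(O)$ is contractible.*

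(b) *Suppose $\Theta(O[1/g])$ is contractible. There is an acyclic excisive functor $\Theta_g$ on $O$-algebras, supported on $g$ and on every element supporting $\Theta$, such that $\Theta_g(A)\simeq\Theta(A)$ whenever $\Theta(A[1/g])$ is contractible.*

(c) *Let $\Theta$ be supported on $g_1,\dots,g_r$, let $X$ be a quasi-compact quasi-separated scheme, and put $Y=V(g_1,\dots,g_r)\subset X$. If $Y$ is empty, $\Theta(X)$ is contractible. If $Y=\{y\}$, then $\Theta(X)\simeq\Theta(\mathcal O_{X,y})$.*

*Suppose $Y$ is a Noetherian space of dimension at most one, and $\Theta(\mathcal O_{X,\eta})$ is contractible for every nonclosed $\eta\in Y$. If $X$ is bad, so is $\mathcal O_{X,z}$ for some closed $z\in Y$. If $\Theta(\mathcal O_{X,z})$ is contractible for all closed $z\in Y$, so is $\Theta(X)$.*

*Proof.* For (a), take a map $S^k\to\Theta(O)$. Its spaces of nullhomotopies over varying $O$-algebras form an acyclic excisive functor with the same supports. For (b), let $\Theta_g(A)$ be the fibre of $\Theta(A)\to\Theta(A[1/g])$ over the point coming from $\Theta(O[1/g])$.

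In (c), the sheaf $\Theta|_X$ is contractible on $X\setminus Y$, so it is the direct image of a sheaf on $Y$. Suppose all its stalks are nonempty. Choose a section near the generic points of $Y$. The finitely many remaining closed points can be added one at a time. Indeed, each punctured local space is a finite discrete set of nonclosed points, on which the sheaf is contractible. Applying this to nullhomotopies gives the last assertion. ∎

We call $Y$ the *support* of $\Theta$ on $X$.

## 4. Polydiscs

The induction takes place in a class of local rings that need not be Noetherian. No coefficient subring is assumed to exist.

**Definition 4.1.** A *polydisc of dimension $n$* consists of a local ring $O$, *coordinates* $x_1,\dots,x_n$ in its maximal ideal, and a monoid $M\supset O^\times$ of nonzerodivisors, called *monomials*. The monoid carries a nonzero homomorphism $v:M\to\mathbb R_{\ge0}$ with $v(a)\le v(b)$ if and only if $b\in aM$. For some nonunit $c\in M$, we require:

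- **(P1)** the coordinates form a regular sequence on $O/c$ in every order;
- **(P2)** modulo the coordinates, every element of $O$ is a monomial or a multiple of $c$.

Both conditions then hold for every nonunit monomial. For (P2), iterate the condition. For (P1), let $x_J$ be any subset of the coordinates. Then $c$ is a nonzerodivisor on $O/(x_J)$. Hence $O/(x_J,c^N)$ is filtered by copies of $O/(x_J,c)$, and it contains $O/(x_J,c')$ for every divisor $c'$ of $c^N$. The same reasoning shows that (P1) for two nonzerodivisors implies (P1) for their product.

Let $\mathfrak a$ be the ideal generated by the nonunit monomials. The maximal ideal of $O$ is $\mathfrak a+(x_1,\dots,x_n)$. If $v(M)$ is discrete, a generator of $M/O^\times$ is called a *uniformizer*. A local ring is a polydisc with uniformizer $\varpi$ whenever $\varpi$ is a nonzerodivisor, (P1) holds modulo $\varpi$, and $\varpi$ and the coordinates generate the maximal ideal.

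**Theorem 4.2 (Vanishing on polydiscs).** *Let $O$ be a polydisc of dimension $n$. If $\Theta$ is supported on the coordinates and the nonunit monomials, then $\Theta(O)$ is contractible.*

*Proof of Theorem 1.3 from Theorem 4.2.* We induct on $\dim R$. Zariski sheaves on $\operatorname{Spec}R$ are hypercomplete, so we may assume that $R$ is local. Fields are covered by acyclicity. For $g$ in the maximal ideal, the inductive hypothesis makes every acyclic excisive functor contractible on $R[1/g]$. By Lemma 3.1(b), we may therefore assume that $\Theta$ is supported on a regular system of parameters. One parameter is a uniformizer and the others are coordinates, so Theorem 4.2 applies. ∎

We prove Theorem 4.2 by induction on $n$. For $n=0$, take a nonunit monomial $c$ and put $I=\bigcap_Nc^NO$. Then $cI=I$, and $O/I$ is a valuation ring by (P2). Property (E4) gives $\Theta(O)\simeq\Theta(O/I)\simeq *$.

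For the rest of this part, let $n\ge1$ and assume the theorem in smaller dimensions. Write $x=x_1$ and $x'=(x_2,\dots,x_n)$. **All functors are supported on $x'$.** By Lemma 3.1(a), it suffices to show that $O$ is not bad.

**Lemma 4.3 (Consequences of the inductive hypothesis).** *Let $A$ be a local algebra.*

(a) *If $A$ is a polydisc with coordinates $x'$, and $\Theta(A[1/\varpi])$ is contractible for a nonunit monomial $\varpi$, then $\Theta(A)$ is contractible.*

(b) *If $x'$ generates the maximal ideal of $A$ and is regular in every order, then $\Theta(A)$ and $\Theta(\mathbb P^1_A)$ are contractible.*

*Proof.* For (a), apply the inductive hypothesis to $\Theta_\varpi$. In (b), $A$ is a field or a polydisc of dimension $n-2$ with uniformizer $x_2$. So $\Theta(A)$ is contractible.

The support on $\mathbb P^1_A$ is the closed fibre. The local ring at its generic point again satisfies the hypothesis of (b). The local ring at a closed point is a polydisc with coordinates $x'$, whose uniformizer is a monic polynomial in a suitable affine coordinate. Inverting that polynomial leaves only the generic point in the support. Part (a) and Lemma 3.1(c) finish the proof. ∎

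Let $c$ be a nonunit monomial of a polydisc $O$ with residue field $k$. Let $X_c$ be the blow-up of $(c,x)$; its closed fibre is $\mathbb P^1_k$. We call the chart
$$U_c=O[y]/(cy-x)$$
a *closed disc*. We call the local ring $N_c$ of $X_c$ at $\infty\in\mathbb P^1_k$ its *node*, and write $y'=c/x\in N_c$.

Modulo $c$, the two charts of $X_c$ are
$$(O/(c,x))[y]\qquad\text{and}\qquad(O/c)[y']/(xy').$$
It follows that $c$ is a nonzerodivisor on $X_c$, and that $x'$ is regular in every order modulo $c$.

**Lemma 4.4 (Points of a closed disc).** *Let $\eta$ be the generic point of $\mathbb A^1_k\subset\operatorname{Spec}U_c$. Let $z\in\mathbb A^1_k$ be a closed point, and let $\varphi\in O[y]$ be a monic lift of its minimal polynomial. Then $U_{c,\eta}$ is a polydisc with coordinates $x'$, and $U_{c,z}$ is a polydisc with coordinates $(\varphi,x')$. Their monomials are the unit multiples of those of $O$.*

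*If $\Theta$ is supported on $c$, it is contractible on $U_{c,\eta}$, on $U_{c,z}[1/\varphi]$ and on $N_c[1/y']$. If moreover $U_c$ is bad, then some $U_{c,z}$ is bad.*

*Proof.* Condition (P1) follows from the first chart above, because $\varphi$ is monic. Every element of $O/(c,x,x')$ is zero or the image of a monomial. So a nonzero polynomial over this ring is a monomial times a polynomial with nonzero reduction over $k$. The second factor is a unit at $\eta$. It is also a unit at $z$ if its degree is less than $\deg\varphi$. This proves (P2) in both cases.

The inductive hypothesis now applies to $U_{c,\eta}$. The support on each of the two localizations is $\{\eta\}$, and the support on $U_c$ is $\mathbb A^1_k$. Apply Lemma 3.1(c). ∎

## 5. Discrete values

**Proposition 5.1.** *Theorem 4.2 holds in dimension $n$ if $v(M)$ is discrete.*

*Proof.* Suppose that $O$ is bad.

*1. A sequence of quadratic transforms.* We construct bad polydiscs $O_j$ with uniformizer $u_j$ and coordinates $(w_j,x')$, starting from $O_0=O$ and $w_0=x$. The blow-up of $(u_j,w_j)$ is bad by (E3) and Lemma 4.3(b).

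The support on this blow-up is the preimage of the closed point of $O$. It consists of the new exceptional line and germs of at most two earlier ones. At their generic points $\Theta$ is contractible, by Lemma 4.4. So the local ring $O_{j+1}$ at some closed point $z_j$ of the new line is bad. Put
$$(u_{j+1},w_{j+1})=\begin{cases}(u_j,\ \varphi(w_j/u_j))&\text{if } z_j\ne\infty,\\ (w_j,\ u_j/w_j)&\text{if } z_j=\infty,\end{cases}$$
with $\varphi(y)=y$ if $z_j=0$. In both cases $O_{j+1}/u_{j+1}$ is a localized polynomial ring in one variable over $O_j/(u_j,w_j)$. Hence $O_{j+1}$ is a polydisc. On $O_1$-algebras, $\Theta$ is supported on $u_1$.

For $j\ge1$, call $u_j$ *exceptional*. Call $w_j$ exceptional if it is the equation of the strict transform of an earlier exceptional divisor. Then $u_1$ is a unit times a product of positive powers of the exceptional parameters of $O_j$.

We have $O_{j+1}/w_{j+1}=O_j/u_j$ if $z_j=\infty$, and $O_{j+1}/w_{j+1}=O_j/w_j$ if $z_j=0$. By induction, each exceptional parameter is a nonzerodivisor modulo which $x'$ is regular in every order. The same is therefore true of $u_1$ in each $O_j$, and in the bad ring $O_\infty=\operatorname{colim}O_j$.

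*2. The point $\infty$ occurs finitely often.* Then $u_j=u$ is constant for $j\ge j_0$, and $O_\infty$ is a polydisc with uniformizer $u$ and coordinates $x'$. The ring $O_\infty[1/u]$ is a localization of $O_{j_0}[1/u]$. Its support is empty or is the generic point of an exceptional line. Lemma 4.3(a) makes $\Theta(O_\infty)$ contractible, a contradiction.

From now on, assume that $\infty$ occurs infinitely often.

*3. Monomials in the limit.* Let $M_\infty$ be the monoid generated by the units and all exceptional parameters. A ratio of two of its elements is a unit times $u_j^aw_j^b$ for some $j$. If $a$ and $b$ have opposite signs, the next transform either removes this sign difference or lowers $|a|+|b|$. So any ratio, or its inverse, lies in $M_\infty$.

Suppose $z_j=\infty$ with $j\ge1$, and suppose $w_{j+1}$ divides no power of $u_{j+1}$. Then it is divisible by all such powers, and every later point is $0$. This is excluded. Hence $u_j$ divides a power of $u_{j+1}$ for every $j\ge1$.

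Every nonunit of $M_\infty$ is divisible by some $u_j$ and divides a power of $u_1$. The order on $M_\infty/O_\infty^\times$ is therefore archimedean, and it is defined by a homomorphism $v$ to $\mathbb R_{\ge0}$.

*4. Condition (P2) in the limit.* Work modulo $x'$, and let $h\in O_j$. If $h$ lies in every power of $(u_j,w_j)$, it is divisible by $u_1$ in $O_\infty$.

Otherwise let $\nu$ be its order, and write $h$ as a form of degree $\nu$ in $u_j,w_j$. Then $h=u_{j+1}^\nu h'$, where $h'$ vanishes at $z_j$ to order at most $\nu$ along the exceptional line. Thus $h'$ has order at most $\nu$. If its order equals $\nu$, a form of degree $\nu$ representing $h'$ has unit coefficient at $w_{j+1}^\nu$. If in addition $z_{j+1}=\infty$, the next transform of $h'$ is a unit.

Each occurrence of $\infty$ therefore lowers a positive order. Eventually $h$ becomes a monomial. So $O_\infty$ is a polydisc with coordinates $x'$, and Lemma 4.3(a) again gives a contradiction. ∎

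## 6. Dense values

We now assume that $v(M)$ is dense in $\mathbb R_{\ge0}$. Throughout this section, $\Theta$ is supported on the nonunit monomials and on $x'$.

### 6.1. Saturation

**Lemma 6.1 (Saturation).** *Suppose $O$ is bad and $\Theta$ is also supported on $x$. There is a local map $O\to O^\sharp$ to a bad polydisc with the same coordinates, preserving monomials and their values, such that:*

1. *every nonnegative real number is the value of a monomial;*
2. *every decreasing sequence of cosets $a_i+c_iO^\sharp$, with monomials $c_i$, has a common element.*

*Proof.* *1. The ring.* Let ${}^*O$ and ${}^*M$ be the ultrapowers for a nonprincipal ultrafilter on $\mathbb N$. Taking limits of values gives a surjection $v:{}^*M\to[0,\infty]$. Put
$$S=v^{-1}(0),\qquad I=\mathfrak a\,{}^*O,\qquad \mathfrak q=I+(x,x').$$

By density, every element of ${}^*M\setminus S$ lies in $I$. No element of $S$ lies in $\mathfrak q$, because monomials are nonzerodivisors on $O/(x,x')$. By (P2), the complement of $\mathfrak q$ consists of the elements congruent to a member of $S$ modulo $(x,x')$. So $\mathfrak q$ is prime.

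Put $O^\sharp=({}^*O)_{\mathfrak q}$. Its monomials are the unit multiples of elements of ${}^*M$ of finite value. Conditions (P1) and (P2) pass to ultrapowers and to this localization, and (1) holds.

*2. Badness.* Every finitely presented $O$-algebra mapping to ${}^*O$ also maps to $O$. So ${}^*O$ is bad, by (E1). For $s\in S$, density gives $sI=I$. Apply (E4) and take the colimit over $S$. The support on $S^{-1}\,{}^*O$ is the single point $\mathfrak q$, so we obtain
$$\Theta({}^*O)\simeq\Theta(O^\sharp)\times_{\Theta(O^\sharp/I)}\Theta({}^*O/I).$$

The rings $O^\sharp/I$ and $O/\mathfrak a$ are polydiscs with uniformizer $x$ and coordinates $x'$. By Lemma 4.3(a), $\Theta$ is contractible on both. In particular ${}^*O/I$, which receives a map from $O/\mathfrak a$, is not bad. Hence $O^\sharp$ is bad.

*3. Decreasing cosets.* The ultrapower is $\aleph_1$-saturated: a countable system of first-order conditions has a solution if each finite subsystem does.

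First, any $s_1,s_2,\ldots\notin\mathfrak q$ have a common multiple $s\notin\mathfrak q$. Indeed, choose $d_i\in M$ of positive values tending to $0$. The conditions $s_i\mid s$ and $s\notin(d_i,x,x')$ are finitely satisfiable by products of the $s_i$.

Now take $c_i\in{}^*M$, and write $a_j-a_i=c_ie_{ij}$ for $j\ge i$. Use one such $s$ to clear the denominators in all these elements and equations. The system $A-sa_i=c_iT_i$ is then finitely solvable in ${}^*O$, hence solvable. The element $A/s$ lies in every coset. ∎

### 6.2. Passing to a closed disc

The centre $O/(c,x)$ of a blow-up is now nonreduced, so Lemma 4.3(b) does not apply to it. We subdivide the blow-up to make its centres approach $O/(\mathfrak a,x)$.

**Lemma 6.2 (Subdivision).** *Suppose $v(M)=\mathbb R_{\ge0}$ and $O$ is bad. For every nonunit monomial $c$, either $U_c$ or $N_c$ is bad.*

*Proof.* Suppose neither is bad. Zariski descent gives
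$$\Theta(X_c)\simeq\Theta(U_c)\times_{\Theta(N_c[1/y'])}\Theta(N_c).$$
By Lemma 4.4, there is a point $\theta\in\Theta(X_c)$.

*1. A chain of blow-ups.* For $m\ge1$, choose a monomial $c_m$ of value $v(c)/m$. Put $Z_m=O/(c_m,x)$ and $y_j=x/c_m^j$. Let $X^{(0)}=\operatorname{Spec}O$, and let $X^{(j)}$ be the blow-up of $X^{(j-1)}$ along the regular sequence $(c_m,y_{j-1})$ in the chart $O[y_{j-1}]$.

Each centre is $\operatorname{Spec}Z_m$, and each exceptional divisor is $D_j=\mathbb P^1_{Z_m}$. The next centre is a section of $D_j$. So $D_j$ lifts isomorphically to all later stages.

*2. The restrictions of $\theta$.* There is a map $X^{(m)}\to X_c$. On the chart with coordinates $y_{j-1}$ and $y_j^{-1}$, the function $c/x$ equals $c_m^{m-j}y_j^{-1}$ up to a unit.

For $j<m$, this function vanishes on $D_j$. Its zero locus in $X_c$ is a closed subscheme of $\operatorname{Spec}O$. Hence $D_j\to X_c$ factors through $\operatorname{Spec}Z_m$, and $\theta|_{D_j}$ comes from $\Theta(Z_m)$.

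The last divisor $D_m$ maps to $\mathbb P^1_{O/(c,x)}\subset X_c$ by the natural closed immersion. We have $\operatorname{colim}_mZ_m=O/(\mathfrak a,x)$, and Lemma 4.3(b) applies to this ring. By (E1), $\theta|_{D_m}$ also comes from $\Theta(Z_m)$ when $m$ is large.

*3. Descent along the chain.* Fix such an $m$. By (E3) and (E2), the pullback of $\theta$ descends from $X^{(m)}$ to $X^{(m-1)}$. Its restrictions to $D_1,\dots,D_{m-1}$ are unchanged. Repeating this gives a point of $\Theta(O)$, a contradiction. ∎

**Lemma 6.3 (A smaller bad disc).** *Suppose $v(M)=\mathbb R_{\ge0}$, the ring $O$ is bad, and $\Theta(O[1/x])$ is contractible. Then some $U_c$ is bad.*

*Proof.* The support on $U_c[1/x]$ is empty, so we may replace $\Theta$ by $\Theta_x$. As $v(c)$ decreases to $0$, the nodes $N_c$ form a direct system.

In its colimit $N$, the element $x$ divides every nonunit monomial, and $N/x=O/(\mathfrak a,x)$. Thus $N$ is a polydisc with uniformizer $x$ and coordinates $x'$. By Lemma 4.3(a) and (E1), some $N_c$ is not bad. Lemma 6.2 applies. ∎

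### 6.3. A minimal bad disc

For $a\in\mathfrak a$, the element $x-a$ can replace $x$ as a coordinate. Write $U(a,c)=O[(x-a)/c]$ for the resulting closed disc. We say that $U(a',c')$ lies *inside* $U(a,c)$ if $c\mid c'$ and $a'\equiv a\pmod c$.

**Lemma 6.4 (A bad point of degree at least two).** *Suppose $O$ is bad and $\Theta(O[1/x])$ is contractible. There is a closed disc $U(a,c)$ over $O^\sharp$ whose local ring at some closed point of degree at least two is bad.*

*Proof.* The support on $U(a,c)[1/x]$ is empty, so we may replace $\Theta$ by $\Theta_x$. We then replace $O$ by $O^\sharp$. Bad closed discs exist by Lemma 6.3.

*1. Decreasing sequences.* Let $U(a_i,c_i)$ be a sequence of bad discs, each inside the previous one, with $v(c_i)$ strictly increasing. By Lemma 6.1, we may take all $a_i$ equal to one element $a$. Put $y_i=(x-a)/c_i$, and let $A_i$ be the local ring of $U(a,c_i)$ at the origin of its closed fibre. The polydisc $A_i$ maps to a bad local ring of $U(a,c_{i+1})$, so it is bad.

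Suppose that $v(c_i)\to\infty$. In $A=\operatorname{colim}A_i$, each $y_i$ is divisible by every monomial. So $A/d=O/(d,x-a)$ for each nonunit monomial $d$. Then $A$ is a bad polydisc with coordinates $x'$, contrary to Lemma 4.3(a).

Hence $v(c_i)\to v(c)$ for some monomial $c$. Apply Lemma 6.2 to $A_i$ and the monomial $c/c_i$. The closed disc is a localization of $U(a,c)$. The nodes $N_i$ form a direct system, all containing $y'=c/(x-a)$.

In $N=\operatorname{colim}N_i$, the element $y'$ divides every $c/c_i$, and $N/y'=O/(\mathfrak a,x)$. So $N$ is a polydisc with uniformizer $y'$ and coordinates $x'$. By Lemma 4.4 and (E1), $\Theta(N[1/y'])$ is contractible. Lemma 4.3(a) shows that $N$ is not bad. Thus some $N_i$ is not bad, and $U(a,c)$ is bad.

*2. The minimal disc.* Every chain of discs has a cofinal sequence, because the values $v(c)$ are real. By Step 1 and Zorn's lemma, there is a minimal bad disc $U(a,c)$. Lemma 4.4 gives a closed point with bad local ring.

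If this point were rational, we could change $a$ to make it the origin. Lemmas 4.4 and 6.3 would then give a bad disc $U(a,cc')$ with $v(c')>0$. This contradicts minimality. ∎

### 6.4. Completion of the induction

*Proof of Theorem 4.2 for dense values.* Suppose that $O$ is bad. By Lemma 4.4, the local ring produced by Lemma 6.4 again satisfies the hypotheses of Lemma 6.4. Iteration gives bad polydiscs $O=O_0\to O_1\to\cdots$.

Their colimit $O_\infty$ is bad. It inherits monomials, and it satisfies (P1) for the coordinates $x'$. We show that it satisfies (P2). Lemma 4.3(a) then gives a contradiction.

Fix a nonunit monomial $\pi$ of $O$. Say that $h\in O_j$ *has order $\nu$* if $h\equiv mh_1\pmod{x'}$, where $m$ is a monomial and $h_1$ is congruent modulo $(\mathfrak a,x')$ to a unit times the $\nu$th power of the first coordinate. An element of order zero is a monomial modulo $x'$. It therefore suffices to prove two assertions:

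- The image in $O_{j+1}$ of any $h\in O_j$ lies in $(\pi,x')$ or has an order.
- If $h$ has order $\nu$, its image has an order at most $\nu/2$.

Let $O_{j+1}$ be the local ring of $U(a,c)$ at $z$, and write $x-a=cy$ for the first coordinate of this disc. Repeated use of (P2) in $O_j^\sharp$ gives, for any $N$,
$$h\equiv\sum_{i<N}m_ic^iy^i\pmod{(c^N,x')},$$
where each $m_i$ is a monomial or zero. Take $N$ with $\pi\mid c^N$.

If every $m_ic^i$ is divisible by $c^N$, then $h\in(\pi,x')$. Otherwise factor out a coefficient of least value. The remaining factor has nonzero reduction $F\in k[y]$. So $h$ has order $\operatorname{ord}_zF\le(\deg F)/2$. This proves the first assertion.

For the second, we may assume $h=h_1$ and $N>\nu$. Reducing the expansion in $O_j^\sharp$ modulo $(\mathfrak a,x')$ shows that $m_\nu$ is a unit. The terms with $i>\nu$ have value greater than $\nu v(c)$, so $\deg F\le\nu$. ∎

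Together with Proposition 5.1, this proves Theorem 4.2, and hence Theorems 1.3 and 2.2.

# Part III. The space of lifts

## 7. Excision

We return to $B$, $G$ and $\Phi$ from Section 2. Let $A$ be a $B[f]$-algebra on which $f$ is a nonzerodivisor. Let $\mathcal L(A)$ be the fibre of $\Phi(A)\to\Phi(A[1/f])$ over the trivial object. Formal gluing of torsors [BČ22, Lemma 2.2.11] gives
$$\mathcal L(A)\simeq\mathcal L(\widehat A),\tag{7.1}$$
where $\widehat A$ is the $f$-adic completion.

**Lemma 7.1 (Smooth algebras).** *For every smooth $B$-algebra $A$, the map $L\Phi(A)\to\Phi(A)$ is an equivalence. Consequently $L\Phi$ can be computed from any resolution by filtered colimits of smooth $B$-algebras.*

*Proof.* Call a smooth algebra *good* if the assertion holds for all polynomial rings over it. The ring $B$ is good, and goodness passes to retracts and polynomial extensions.

*1. Smooth hypersurfaces.* Let $A$ be good, and let $f\in A$ be a nonzerodivisor with $C=A/f$ smooth. The simplicial ring
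$$A\langle f\rangle_n=A[u_0,\dots,u_n]/(u_0+\dots+u_n-f)$$
is a resolution of $C$. Hence $L\Phi(C)=|\Phi(A\langle f\rangle_\bullet)|$.

After inverting $f$, this resolution becomes the standard simplicial ring $A[1/f][\Delta^\bullet]$. The natural homotopy $g(t)\mapsto g(st)$ contracts $H(A[1/f][\Delta^\bullet])$. By (2.1) and the fibre sequence defining $\mathcal L$,
$$|\Phi(A\langle f\rangle_\bullet)|\simeq|\mathcal L(A\langle f\rangle_\bullet)|.$$

By (7.1), the right side and its map to $\Phi(C)$ depend only on $\widehat A$. Smoothness of $C$ gives $\widehat A\cong C[[f]]$. We may therefore compute with $C[f]$ in place of $A$. In that case the resolution is $C[u_0,\dots,u_\bullet]$, which is simplicially homotopy equivalent to $C$.

Thus $L\Phi(C)\simeq\Phi(C)$. The same argument applies after adjoining variables, so $C$ is good.

*2. General smooth algebras.* Every smooth algebra is a retract of a standard smooth one [Stacks, Tag 07CH]. The latter has the form $B[T][1/g]/(f_1,\dots,f_r)$, where $g$ is a maximal minor of the Jacobian matrix. It is obtained from $B[T,w]$ by successively imposing $gw-1,f_1,\dots,f_r$. Each step is a smooth hypersurface. ∎

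**Theorem 7.2 (Excision for lifts).** *The functors $\Phi$ and $L\Phi$ are excisive Nisnevich sheaves. So is $\Lambda_E$ for every $E$.*

*Proof.* The last assertion follows by taking fibres, and (E1) is clear.

*1. The functor $\Phi$.* Nisnevich descent holds for torsors, and (E4) is an instance of formal gluing. For (E3), let $\rho:X\to\operatorname{Spec}O$ be the blow-up. Since $\rho_*\mathcal O_X=\mathcal O$ and torsors are affine, $\Phi(O)\to\Phi(X)$ is fully faithful. So is $\Phi(Z)\to\Phi(\mathbb P^1_Z)$. It remains to descend a torsor on $X\times\mathbb A^1$ whose restriction to $\mathbb P^1_Z\times\mathbb A^1$ comes from $Z[t]$.

Embed $G$ in some $\mathrm{GL}_r$; the quotient is affine [Čes22, §1.3]. Let $\mathcal V$ be the associated vector bundle. Each derived fibre of $\rho$ is either a point or $\mathbb P^1$ with structure complex $\mathcal O\oplus\mathcal O(-1)[1]$, and $\mathcal V$ is trivial on it. Hence the perfect complex $R\rho_*\mathcal V$ is a vector bundle of rank $r$, and $\rho^*\rho_*\mathcal V\to\mathcal V$ is an isomorphism. The reduction to $G$ is a section of an affine scheme, so it descends as well.

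*2. Descent and (E4) for $L\Phi$.* Let $O\to O'$ be a map of $B[f]$-algebras inducing a quasi-isomorphism of Koszul complexes on $f$. We claim that
$$L\Phi(O)\simeq L\Phi(O[1/f])\times_{L\Phi(O'[1/f])}L\Phi(O').$$
This includes (E4). It also includes étale maps that are isomorphisms modulo $f$. These squares, together with $L\Phi(0)\simeq *$ from Lemma 7.1, give Zariski and Nisnevich descent [AHW17, §§2–3].

Choose compatible cofibrant polynomial resolutions $O_\bullet\to O'_\bullet$ over $B[f]$. By Lemma 7.1, there is a fibre sequence with connected base
$$|\mathcal L(O_\bullet)|\to L\Phi(O)\to L\Phi(O[1/f]),$$
and likewise for $O'$. We must compare the two fibres.

The map of degreewise completions $\widehat O_\bullet\to\widehat O'_\bullet$ is a weak equivalence, since it is one modulo every power of $f$. By cofibrancy, $O'_\bullet\to\widehat O'_\bullet$ lifts to $\widehat O_\bullet$ up to simplicial homotopy. The composite $O_\bullet\to O'_\bullet\to\widehat O_\bullet$ is then homotopic to the completion map.

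These maps and homotopies extend to the completions. So $\widehat O_\bullet\to\widehat O'_\bullet$ is a simplicial homotopy equivalence. Any functor preserves such equivalences, and (7.1) proves the claim.

*3. Blow-ups for $L\Phi$.* Choose a polynomial resolution $O_\bullet$ over $B[a,b]$. Let $U_\bullet$ and $U'_\bullet$ be the two charts of the blow-up of $(a,b)$, and let $W_\bullet$ be their intersection. For $A=O,U,U',W$, write $\bar A_\bullet=A_\bullet/(a,b)$.

Because $(a,b)$ is regular in $O$, these eight simplicial rings resolve the corresponding rings for $O$. Their terms are polynomial or Laurent polynomial algebras over $B$, so they compute $L\Phi$.

Each map $A_n\to\bar A_n$ has a section. By (2.1), the fibre of $\Phi(A_n)\to\Phi(\bar A_n)$ is therefore connected; call it $F(A_n)$. Step 1 for $O_n$ gives
$$F(O_n)\simeq F(U_n)\times_{F(W_n)}F(U'_n).$$

This square remains cartesian after realization. Moreover, $|F(A_\bullet)|$ is the fibre of $L\Phi(A)\to L\Phi(\bar A)$. Both sides of (E3) thus have the same fibre over the connected space $L\Phi(Z)$. ∎

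## 8. Parahoric structures at infinity

Put $s=t^{-1}$. First suppose that $G$ is split and pinned. Each face $J$ of the fundamental alcove gives a smooth affine group scheme $\mathcal G_J$ over $\mathbb P^1_{\mathbb Z}$. It equals $G$ over $\mathbb A^1$ and is the parahoric group scheme of type $J$ along $s=0$. The associated affine flag variety $\mathrm{Fl}_J$ is ind-projective over $\mathbb Z$. See [BT84, 3.9.4], [Fal03] and [Lou23].

A *parahoric structure* on $E\in\Phi(O)$ is a locally constant choice of $J$, together with an extension of $E$ to a $\mathcal G_J$-torsor over $\mathbb P^1_O$. Extension of structure group makes these structures a partially ordered set $\mathcal P_E(O)$.

This definition does not depend on the pinning. Pinned automorphisms permute the groups $\mathcal G_J$. An inner automorphism lifts fppf locally to some $g\in G(O)$, and translation by $g$ identifies the two sets of structures. The choice of $g$ is immaterial, because the centre of $G$ is central in every $\mathcal G_J$. The definition therefore descends to arbitrary $G$.

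**Theorem 8.1 (A cdh-local lift).** *Let $R$ be a regular local $B$-algebra, and let $E\in\Phi(R)$ be trivial over the fraction field of $R$. Then $\Lambda_E^{\rm cdh}(R)$ is nonempty.*

*Proof.* *1. From parahoric structures to lifts.* Let $\Psi_m(O)$ be the groupoid of objects of $\Phi(O)$ with a chain $p_0\le\dots\le p_m$ of parahoric structures. Such a chain is determined by $p_0$ and the types.

Étale locally on $B$, the functor $\Psi_m$ is thus a disjoint union of stacks of $\mathcal G_J$-torsors on $\mathbb P^1$ trivialized at $t=0$. These stacks are algebraic and locally of finite presentation, with affine diagonal [HR19]. They are smooth, because coherent $H^2$ vanishes on a curve.

A smooth algebraic stack with affine diagonal is left Kan extended from smooth algebras [EHKSY20, Proposition A.0.4]. By Lemma 7.1, the space of lifts of $\Psi_m\to\Phi$ to $L\Phi$ is therefore contractible. So the lifts can be chosen compatibly in $m$. Taking fibres over $E$ gives a natural map
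$$|\mathcal P_E(O)|\longrightarrow\Lambda_E(O),\tag{8.1}$$
where the source is the realization of the nerve.

*2. Fibres of $E$.* We use purity on relative curves over valuation rings [GL24, §6]. In our setting it says the following. If $V$ has finite rank and fraction field $K$, a $G$-torsor over $\mathbb A^1_V$ extends to $\mathbb P^1_V$ whenever its generic fibre extends to $\mathbb P^1_K$.

For a discrete valuation ring, this and (F) show that triviality passes from the fraction field to the residue field. Each residue field of $R$ is reached from the fraction field by a chain of discrete valuation rings, obtained from regular parameters. Hence $E$ is trivial over $\kappa[t]$ for every field $\kappa$ over $R$.

*3. Valuation rings.* Let $V$ be a valuation ring of finite rank over $R$, with fraction field $K$. By Step 2, $E_V$ extends to $\mathbb P^1_V$. Over the strict henselization $V^{\rm sh}$, the group splits and this extension is trivial over $V^{\rm sh}[[s]]$. Formal gluing identifies $\mathcal P_E$ there with $\coprod_J\mathrm{Fl}_J$. The valuative criterion and descent give
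$$\mathcal P_E(V)=\mathcal P_E(K).$$

The torsor $E_K$ is trivial. So $\mathcal P_E(K^{\rm sep})$ is the poset of facets of the Bruhat–Tits building of $G$ over $K^{\rm sep}((s))$, and $\mathcal P_E(K)$ is the poset of its Galois-stable facets. The realization of the latter is the Galois-fixed locus in the building. This locus contains the origin and is convex, so it is contractible.

*4. Sheafification.* By passage to filtered colimits, $|\mathcal P_E|$ is contractible on every valuation ring over $R$. The cdh topos of $R$ is hypercomplete, and its points are henselian valuation rings [EHIK21, Theorem B and §2.1]. Thus the cdh sheafification of $|\mathcal P_E|$ is the final sheaf. The map (8.1) gives the required point. ∎

# Part IV. Torsors on affine space

## 9. Completion of the theorem

*Proof of Theorem 1.1.* It suffices to prove the second assertion. We may assume that $R$ is a domain, with fraction field $K$.

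*1. One variable over a local ring.* If $E$ is generically trivial, it is trivial over $\mathbb A^d_K$ by [Čes24, Theorem 1.5]. In either case of the theorem, induction on $d$ shows that $E|_{t_d=0}$ is extended from $R$, hence Zariski locally trivial over $R'=R[t_1,\dots,t_{d-1}]$. Moreover, $E$ is trivial over $\operatorname{Frac}(R')[t_d]$; in characteristic zero this follows from (F).

Replace $R$ by $R'$. By Quillen patching [Čes22, §5.1], we may then localize. It remains to show that $E$ is trivial when $R$ is local, $d=1$, and $E$ is trivial both at $t=0$ and over $K[t]$.

*2. Reduction to a simply connected group.* Choose a central extension $1\to T\to G'\to G\to1$ with $T$ a quasi-trivial torus and $G'_{\rm der}$ simply connected [Čes22, Appendix A].

The obstruction to lifting $E$ to $G'$ lies in the Brauer group of a finite étale cover of $R[t]$. It vanishes generically, so it vanishes by regularity. A lift $E'$ is trivial at $t=0$ and over $K[t]$, since $H^1(R,T)$ and $H^1(K[t],T)$ vanish. Fix a trivialization of $E'$ at $t=0$.

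Put $C=G'/G'_{\rm der}$. Since $H^1(R[t],C)=H^1(R,C)$ [CTS87, Lemma 2.4], the torsor $E'/G'_{\rm der}$ has a section compatible with this trivialization. The section reduces $E'$ to $G'_{\rm der}$. The reduction is trivial at $t=0$. It is also trivial over $K[t]$, because $C(K[t])=C(K)$. We may thus assume that $G$ is simply connected.

*3. A smooth base for the group.* Let $G_0$ be the split form of $G$ over $\mathbb Z$, and embed $\operatorname{Aut}(G_0)$ in some $\mathrm{GL}_r$. Since $R$ is local, $G$ is pulled back from the smooth $\mathbb Z$-scheme $\mathrm{GL}_r/\operatorname{Aut}(G_0)$.

A parabolic subgroup witnessing total isotropy lifts this map to the smooth scheme of parabolics of its type. Choose an affine open $\operatorname{Spec}B$ containing the image of the closed point. We are now in the setting of Section 2, with $E\in\Phi(R)$.

*4. The lift.* Theorem 8.1 gives a point of $\Lambda_E^{\rm cdh}(R)$. By Theorems 7.2 and 2.2, $\Lambda_E(R)$ is nonempty. By (2.2), $E$ is trivial. ∎

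**Corollary 9.1 (Quadratic spaces and Azumaya algebras).** *Let $R$ be a regular ring that is flat over $\mathbb Z$, and put $S=R[t_1,\dots,t_d]$.*

1. *A nonsingular quadratic space of even rank over $S$ is extended from $R$ if its fibre at the origin contains a hyperbolic plane. Here $2$ need not be invertible.*
2. *An Azumaya $S$-algebra is extended from $R$ if its fibre at the origin has the form $M_m(\mathcal A)$ with $m\ge2$.*

*Proof.* In each case, consider the torsor of isomorphisms from the constant object defined by the fibre at the origin. It is trivial along the zero section. In (2) its structure group is totally isotropic, so Theorem 1.1 applies.

In (1) it is a torsor under an orthogonal group. Its quotient by the special orthogonal group is an étale double cover of $\mathbb A^d_R$, split at the origin. This cover is split, because $R$ is normal and its generic points have characteristic zero. The torsor therefore reduces to the special orthogonal group, compatibly with its trivialization at the origin. That group is totally isotropic, and Theorem 1.1 applies again. ∎
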